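\documentclass[reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\pri}{\mathfrak{p}}
\newcommand{\qri}{\mathfrak{q}}
\newcommand{\proj}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\hF}{h_{\mathrm{Fal}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}

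\begin{document}

\title{Rational Points on Superelliptic Curves via Isogeny Estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ellenberg and Hast used Kim's method to prove finiteness of rational points on curves over $\Q$ that dominate a CM curve, and hence on superelliptic curves. We strengthen this finiteness in the direction of effectivity. For any curve of genus at least two over any number field, and any finite list of known points, we compute a positive-density set of primes at which the residue disks of the known points contain no further rational point. As an application, for every separable $f$ of degree at least two over every number field, we determine the rational points of $y^d=f(x)$ for all $d$ divisible by an effective integer depending on $f$ and the field. For reducible $f$ over $\Q$, and for twisted Fermat curves over any number field, we determine them for a decidable set of exponents of density one. No hypothesis on Mordell--Weil ranks or on modularity is needed.
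\end{abstract}

\section{Introduction}

A smooth projective curve $Y$ of genus at least $2$ over a number field $K$ has finitely many rational points, by Faltings \cite{Fal}. No algorithm is known that is guaranteed to list them.

Much of the interest of Kim's non-abelian Chabauty method lies in the hope that it will supply one. Building on Coates and Kim \cite{CK}, Ellenberg and Hast used that method to prove the following.

\begin{theorem}[Ellenberg--Hast \cite{EH}]
\label{th:eh}
Let $Y$ and $X$ be curves over $\Q$ of genus at least $2$, with the Jacobian of $X$ of CM type. If $Y$ dominates $X$ over some number field, then $Y(\Q)$ is finite. Superelliptic curves $y^d=f(x)$ over $\Q$ of genus at least $2$ also have finitely many rational points.
\end{theorem}

Dogra \cite{Dog} and Hast \cite{Hast} carried the method over to number fields, and Zehavi \cite{Zeh} has removed the CM hypothesis over $\Q$. By other means, the number of rational points has been bounded uniformly \cite{DGH} and explicitly \cite{YYZ} in terms of the genus and the Mordell--Weil rank. None of these results guarantees a way to decide whether a given list of points is complete. The methods that do so need more. For instance, the method of Dem'janenko and Manin \cite{Man} needs a small rank, and Alp\"oge's effective theorem \cite{Alp} needs a totally real field of odd degree and a map to a Hilbert modular stack.

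Ellenberg and Hast explicitly set effectivity aside. The aim of this paper is to take it up, without hypotheses of the kinds just mentioned. For their main examples we obtain the following. Call a solution $(x,y)\in K^2$ of $y^d=f(x)$ \emph{trivial} if $y$ is zero or a root of unity. The trivial solutions, like the points at infinity, can be listed by factoring polynomials.

\begin{theorem}
\label{th:super}
Let $K$ be a number field, and let $f\in\cO_K[x]$ be separable of degree $n\geq2$.
\begin{enumerate}
\item[(a)] Let $H\geq 2$ bound the absolute values of the discriminant of $K$ and of all conjugates of the coefficients of $f$. There is an effective constant $C$, depending only on $n$ and $[K:\Q]$, such that if $d$ is divisible by every positive integer up to $H^C$, then every solution of $y^d=f(x)$ in $K$ has $f(x)\in\{0,1\}$.
\item[(b)] Given $\varepsilon>0$, one can compute $T_0$ such that, for all $T\geq T_0$, at most $\varepsilon T$ exponents $d\leq T$ admit a nontrivial solution.
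\item[(c)] If $K=\Q$ and $f$ is reducible over $\Q$, there is a decidable set of exponents $d$, of density one, for which all solutions are trivial.
\end{enumerate}
\end{theorem}

Here and below, the algorithm deciding a set takes the field and the equations as part of its input. For the CM curves $X$ of Theorem~\ref{th:eh}, the standard examples are Fermat curves, and these we can treat over every number field.

\begin{theorem}
\label{th:fermat}
Let $K$ be a number field and $a,b,c\in K^\times$. There is a decidable set $\cD$ of density one such that, for $d\in\cD$, in every solution of $ax^d+by^d=c$ with $x,y\in K^\times$ both $x$ and $y$ are roots of unity. Consequently, $Y(\Q)$ can be computed for every curve $Y/\Q$ given with a dominant $K$-morphism to one of these curves.
\end{theorem}

Both theorems come from the following refinement of finiteness, valid for all curves. We write $h$ for the Weil height in a fixed projective embedding.

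\begin{theorem}
\label{th:main0}
Let $Y$ be a curve of genus at least $2$ over a number field $K$, and let $Z\subset Y$ be a finite closed subscheme. One can compute a constant $c$ and a decidable set of primes $\pri$ of $K$, of positive lower density, each of which has these properties:
\begin{enumerate}
\item[(i)] if $P,Q\in Y(K)$ have the same reduction modulo $\pri$, then $h(Q)\leq c(1+h(P))$;
\item[(ii)] every point of $Y(K)$ that reduces into $Z$ modulo $\pri$ lies in $Z$.
\end{enumerate}
\end{theorem}

Property (i) for a single prime shows that $Y(K)$ is finite, so this contains Theorem~\ref{th:eh}. It also shows that one rational point in a residue disk effectively determines all the others. A more precise version is Theorem~\ref{th:main} below.

\begin{remark}
The point of Theorems \ref{th:super} and \ref{th:fermat} is their effectivity. That almost all exponents admit only trivial solutions follows from Faltings' theorem, as Granville \cite{Gra} and Heath-Brown \cite{HB} observed for Fermat's equation. Their argument does not certify any particular exponent, because it cannot exclude one unknown point of enormous height whose coordinates are $d$-th powers for every $d$ in a given range.
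\end{remark}

\begin{remark}
These results fall short of the effective Mordell conjecture, even for superelliptic curves. Theorem~\ref{th:main0} does not decide whether a residue disk with no known point is empty. Theorem~\ref{th:super} says nothing about a prescribed small exponent such as $d=2$, and in part (b) we count the exceptional exponents without identifying them. Also, unlike the proof of Theorem~\ref{th:eh}, our proof uses Faltings' isogeny theorem.
\end{remark}

We outline the method in \S\ref{s:sketch}. The geometric input is collected in \S\ref{s:kp} and the input on Galois representations in \S\ref{s:traces}. The main theorem is proved in \S\ref{s:proof}. After some estimates for shifted primes in \S\ref{s:primes}, we prove Theorems \ref{th:super} and \ref{th:fermat} in \S\ref{s:app}.

\section{A sketch of the method}
\label{s:sketch}

Curves are smooth, projective and geometrically connected, and come with projective embeddings. Two algebraic points \emph{meet} at a finite place $w$ of $\Qbar$ if their reductions at $w$ agree. A point meets a set $Z$ at a prime $\pri$ if it meets some $z\in Z$ at some place above $\pri$. Distinct points meet at only finitely many primes, and these are computable. A \emph{Chebotarev set} in a number field $L$ consists of the primes, outside a given finite set, whose Frobenius lies in a given conjugation-stable subset of a finite Galois group $\Gal(M/L)$.

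The Kodaira--Parshin construction attaches to $P\in Y(K)$ an abelian variety with good reduction outside a fixed set. If $P$ meets a known point $z$ at $\pri$, the two abelian varieties have the same Frobenius trace at $\pri$. By Faltings' lemma only finitely many characters can occur. We do not know which of them really do occur, but we can still compute primes at which any two distinct candidates take distinct values. At such a prime, meeting forces an isogeny, and isogeny estimates bound $h(P)$ in terms of $h(z)$.

\begin{theorem}
\label{th:main}
Let $Y/K$ be a curve of genus at least $2$. One can compute a finite extension $L/K$ and a constant $c$ with the following property. Given a finite set $Z\subset Y(\Qbar)$ and $\delta>0$, one can compute a Chebotarev set $\cP$ in $L$, of density at least $1-\delta$, such that for every $\pri\in\cP$:
\begin{enumerate}
\item[(i)] if $P,Q\in Y(K)$ meet at $\pri$, then $h(Q)\leq c(1+h(P))$;
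\item[(ii)] no point of $Y(K)\setminus Z$ meets $Z$ at $\pri$.
\end{enumerate}
\end{theorem}

Theorem~\ref{th:main0} follows on taking $\delta=1/2$ and the primes of $K$ below the degree one primes of $\cP$. It matters later that $L$ does not depend on $Z$.

To solve an equation completely, we must force \emph{every} rational point to meet a known finite set. Perfect powers do this. If $N\pri-1$ divides $d$, then $y^d$ reduces to $0$, $1$ or $\infty$ modulo $\pri$. If two independent functions are $d$-th powers, it is usually enough that a large divisor of $N\pri-1$ divides $d$.

The ingredients have a long history. Parts of Faltings' proof were made effective by Deligne \cite{Del} and in Szpiro's seminar \cite{Szp}, and the isogeny estimates are due to Masser and W\"ustholz \cite{MW}. Alp\"oge and Lawrence \cite{AL} enumerate candidate Galois representations in their algorithm for $Y(K)$, whose termination rests on standard conjectures. We need no conjecture, because we only separate the candidates and never have to eliminate them. Part (ii) can be seen as an effective one-prime counterpart, for rational points, of Stoll's theorem on finite descent and finite subschemes \cite{Sto}. The use of auxiliary primes goes back to Germain and Wendt, and Wendt's criterion was used on average by Adleman and Heath-Brown \cite{AHB}.

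\section{Generalities on Kodaira--Parshin families}
\label{s:kp}

We use repeatedly two standard facts about a nonconstant morphism $\varphi$ of curves. First, $1+h(x)$ and $1+h(\varphi(x))$ agree up to a computable factor. Second, outside a computable finite set of primes, $\varphi$ extends to a finite flat morphism of smooth models. At the remaining places,
\begin{equation}
\label{eq:lift}
\text{if $\varphi(x)$ meets $y$, then $x$ meets a point of $\varphi^{-1}(y)$.}
\end{equation}
Let $\hF$ denote the stable Faltings height. The next statement is well known; see \cite{Rem} for an explicit construction and \cite{AL} for its algorithmic use.

\begin{proposition}
\label{pr:kp}
Given $Y/K$ of genus at least $2$, one can compute a finite extension $K_1/K$, a curve $X/K_1$, a finite \'etale map $\pi\colon X\to Y_{K_1}$, an abelian scheme $\cA\to X$, a finite set $S\ni3$ of rational primes, and a constant $c_1$, such that:
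\begin{enumerate}
\item $\cA[3]$ is constant;
\item over $\cO_{K_1}[1/S]$, the curves are smooth, $\pi$ extends to a finite \'etale map, and $\cA$ extends to an abelian scheme;
\item $c_1^{-1}(1+h(x))\leq\max(1,\hF(\cA_x))\leq c_1(1+h(x))$ for all $x\in X(\Qbar)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Kodaira and Parshin \cite{Par}, some finite \'etale cover of $Y_{\Qbar}$ carries a non-isotrivial smooth proper family of curves. Let $\cA$ be its relative Jacobian. After a further finite \'etale cover, $\cA$ has a full level $3$ structure and a theta structure of level $(4,8)$. The theta constants then define a nonconstant morphism $\Theta$ from the base $X$ to a projective space. Such data can be found by exhaustive search and spread out, which gives (1) and (2).

Put $A=\max(1,h(\Theta(x)))$ and $B=\max(1,\hF(\cA_x))$. Pazuki \cite[Cor.\ 1.3]{Paz} proves that $|A-B/2|\leq C\log(2+\min(A,B))$, with $C$ explicit in terms of the dimension and the level. This gives (3).
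\end{proof}

Let $G_{F,S}$ be the Galois group of the maximal extension of $F$ unramified outside $S$ and $\infty$. A \emph{Weil representation} of $G_{F,S}$ of dimension $N$ is a continuous homomorphism
\[
\rho\colon G_{F,S}\to 1+3M_N(\Z_3)
\]
such that, for all primes $\qri$ not above $S$, the trace of $\Frob_\qri$ is a rational integer of absolute value at most $N\sqrt{N\qri}$. If $F\supseteq K_1$ and $x\in X(F)$, the $3$-adic Tate module of $\cA_x$ is a Weil representation $\rho_x$. Write $\chi_x$ for its character. If $x,z\in X(F)$ meet at a prime $\qri$ not above $S$, then $\cA_x$ and $\cA_z$ have the same reduction, so
\begin{equation}
\label{eq:trace}
\chi_x(\Frob_\qri)=\chi_z(\Frob_\qri).
\end{equation}

\begin{lemma}
\label{le:isog}
There is a computable $c_2$, independent of $F$, such that if $x,z\in X(F)$ and $\chi_x=\chi_z$, then
\[
h(x)\leq c_2\bigl(1+h(z)+\log[F:\Q]\bigr).
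\]
\end{lemma}

\begin{proof}
By the semisimplicity and isogeny theorems \cite{Fal}, $\cA_x$ and $\cA_z$ are isogenous over $F$. By \cite{MW}, in the explicit form of \cite[Th.\ 1.4]{GR}, there is an isogeny between them of degree at most $(2[F:\Q]\max(1,\hF(\cA_z)))^{C}$, with $C$ explicit in terms of the dimension. An isogeny of degree $D$ changes $\hF$ by at most $\frac12\log D$. Now apply Proposition~\ref{pr:kp}(3).
\end{proof}

\section{Traces of Galois representations}
\label{s:traces}

The first two lemmas are standard. We include proofs of the forms we need.

\begin{lemma}
\label{le:conn}
Let $\Gamma$ be a closed subgroup of $1+3M_N(\Z_3)$. The polynomial functions on $\Gamma$ form an integral domain, and the zero set of a nonzero one has Haar measure zero.
\end{lemma}

\begin{proof}
For $\gamma\in\Gamma$, the map $t\mapsto\gamma^t=\exp(t\log\gamma)$ is given by power series converging on $\Z_3$. So for any $m\geq1$, a polynomial vanishing on all powers of $\gamma^m$ vanishes at $\gamma$. Hence every subgroup of finite index is Zariski-dense in $\Gamma$. The Zariski closure of $\Gamma$ is therefore connected, and so irreducible. Moreover, a nonzero polynomial function vanishes on no nonempty open subset of $\Gamma$. Its zero set is then a nowhere dense analytic subset of a $3$-adic manifold, and has measure zero.
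\end{proof}

\begin{lemma}[Faltings' lemma]
\label{le:faltings}
Let $S\ni3$ be a finite set of rational primes, and let $F$ be a number field unramified outside $S$. There is an effective $c_3$, depending only on $N$ and $[F:\Q]$, with the following property. Let $\Sigma$ be the set of primes of $F$, not above $S$, of norm at most $(\prod_{p\in S}p)^{c_3}$. Let $\rho\colon G_{F,S}\to\GL_N(\Z_3)$ be continuous, and let $\psi$ be a class function which is a linear combination of the matrix entries of $\rho$. If $\psi(\Frob_\qri)=0$ for all $\qri\in\Sigma$, then $\psi=0$.
\end{lemma}

\begin{proof}
Let $R$ be the $\Z_3$-span of the image of $\rho$. The map $G_{F,S}\to(R/3R)^\times$ cuts out an extension of degree at most $3^{N^2}$. Put $s=\prod_{p\in S}p$, and adjoin to this extension all roots of $T^{[F:\Q]+1}-s$. We obtain a Galois extension $F'/F$ of bounded degree, in which the ramified primes are exactly those above $S$. By Hensel's bound, its absolute discriminant is at most a bounded power of $s$.

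By \cite[Thm.\ 1.1]{LMO}, each conjugacy class of $\Gal(F'/F)$ is the Frobenius class of an unramified prime of norm at most $2|\Delta_{F'}|^{A}$, with $A$ absolute and effective. So for suitable $c_3$, the Frobenius elements above $\Sigma$ span $R/3R$. By Nakayama's lemma they span $R$.
\end{proof}

We now come to the separation statement. An open and closed subset of $G_{F,S}$ is specified by a subset of a finite Galois group.

\begin{proposition}
\label{pr:sep}
Let $F$ and $S$ be as in Lemma~\ref{le:faltings}. Given $N$ and $\delta>0$, one can compute an open and closed, conjugation-stable set $E\subset G_{F,S}$ of measure less than $\delta$ with the following property. If the characters of two Weil representations of dimension $N$ agree at a single element outside $E$, then they are equal.
\end{proposition}

\begin{proof}
Take $\Sigma$ from Lemma~\ref{le:faltings} in dimension $2N$. Then the character of any continuous $\rho\colon G_{F,S}\to\GL_N(\Z_3)$ is determined by the vector $t(\rho)=(\tr\rho(\Frob_\qri))_{\qri\in\Sigma}$. Let $W$ be the finite set of pairs of \emph{distinct} vectors in $\Z^\Sigma$ whose $\qri$-th entries have absolute value at most $N\sqrt{N\qri}$.

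Let $\cR$ be the set of pairs $(\rho,\rho')$ of continuous homomorphisms to $1+3M_N(\Z_3)$ with $(t(\rho),t(\rho'))\in W$. It contains every pair of Weil representations with distinct characters. Put
\[
E_\infty=\{\sigma\in G_{F,S}: \tr\rho(\sigma)=\tr\rho'(\sigma)\text{ for some }(\rho,\rho')\in\cR\}.
\]
Only finitely many functions $\tr\rho-\tr\rho'$ occur here, and each is nonzero. Lemma~\ref{le:conn}, applied to the image of $\rho\oplus\rho'$, shows that $E_\infty$ has measure zero.

For $j\geq1$, let $\cR_j$ be the set of pairs of continuous homomorphisms to $1+3M_N(\Z/3^j)$ whose pair of trace vectors is congruent modulo $3^j$ to an element of $W$. Define $E_j$ from $\cR_j$ in the same way as $E_\infty$ from $\cR$. By Hermite's theorem, which is effective, $\cR_j$ is finite and computable. So $E_j$ is a computable open and closed set, stable under conjugation.

The sets $E_j$ decrease and contain $E_\infty$. If $\sigma$ lies in all of them, the pairs in $\cR_j$ with equal traces at $\sigma$ form an inverse system of nonempty finite sets. An element of the limit lies in $\cR$, because $W$ is finite. Hence $\bigcap_jE_j=E_\infty$, and the measure of $E_j$ tends to zero. Compute $E_1,E_2,\dots$ until the measure is less than $\delta$.
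\end{proof}

\section{Proof of Theorem~\ref{th:main}}
\label{s:proof}

Take the data of Proposition~\ref{pr:kp}. Let $L$ be the compositum of all extensions of $K_1$ of degree at most $\deg\pi$ that are unramified outside $S$. It is computable by Hermite's theorem. Since $\pi$ is finite \'etale outside $S$, we have $\pi^{-1}(Y(K))\subseteq X(L)$.

With $L$ now fixed, enlarge $S$ so that $L$ and the fields $L(z)$, for $z\in\pi^{-1}(Z)$, are unramified outside $S$. Discard the primes above $S$. Put $\delta'=\delta/(1+\#\pi^{-1}(Z))$.

For (i), apply Proposition~\ref{pr:sep} to $L$ and $\delta'$, and discard the primes whose Frobenius lies in $E$. Suppose $P,Q\in Y(K)$ meet at a remaining prime. By \eqref{eq:lift} they have lifts $x,x'\in X(L)$ that meet there. By \eqref{eq:trace} and the choice of $E$, we have $\chi_x=\chi_{x'}$. Lemma~\ref{le:isog} gives (i), with $c$ independent of $Z$ and $\delta$.

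For (ii), by \eqref{eq:lift} it suffices to do the following for each $z\in\pi^{-1}(Z)$: discard a set of density less than $\delta'$ so that no $x\in X(L)\setminus\{z\}$ meets $z$ at a remaining prime. Let $F=L(z)$, and take $E$ from Proposition~\ref{pr:sep} for $F$ and $\delta'$. View $E$ as a subset of $\Gal(\Qbar/F)\subseteq\Gal(\Qbar/L)$. In the larger group it has measure less than $\delta'/[F:L]$, and it has at most $[F:L]$ conjugates. Discard:
\begin{enumerate}
\item the primes whose Frobenius is conjugate to an element of $E$;
\item the primes at which two distinct conjugates of $z$ over $L$ meet;
\item the primes at which $z$ meets some $x\in X(L)\setminus\{z\}$ with $h(x)\leq c_2(1+h(z)+\log[F:\Q])$.
\end{enumerate}
The first set has density less than $\delta'$. The other two are finite and computable.

Suppose that $x\in X(L)$ meets $z$ at a place $w$ above a remaining prime. For $\sigma$ in the decomposition group of $w$ over $L$, the point $\sigma z$ meets $\sigma x=x$, and hence meets $z$. By (2), $\sigma z=z$. So a Frobenius element at $w$ over $L$ belongs to $\Gal(\Qbar/F)$, and is a Frobenius element over $F$. It lies outside $E$ by (1). Then \eqref{eq:trace} gives $\chi_x=\chi_z$ on $G_{F,S}$. Lemma~\ref{le:isog} and (3) force $x=z$. \qed

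\medskip

One consequence is that computing rational points on curves is no harder than deciding whether there are any. Poonen \cite{Poo} gave a reduction of this kind that uses the existence problem for varieties of higher dimension.

\begin{corollary}
An algorithm deciding whether a finite \'etale cover of $Y$ has a $K$-point yields an algorithm computing $Y(K)$.
\end{corollary}

\begin{proof}
We may assume $Y(K)\neq\emptyset$ and embed $Y$ in its Jacobian $J$. Let $Z$ be the set of points found so far. Take a good prime $\pri$ satisfying (ii), and put $m=\#J(\F_\pri)$. A point of $Y(K)$ congruent to a point of $Z$ modulo $mJ(K)$ meets $Z$ at $\pri$, and so lies in $Z$.

Descent gives a computable finite set of twists of the cover $[m]^{-1}(Y)\to Y$ whose $K$-points together map onto $Y(K)$. The $K$-points of each twist map into a single coset of $mJ(K)$. So $Y(K)=Z$ if and only if the twists to which no point of $Z$ lifts have no $K$-points. If one of them has a point, find it by search, enlarge $Z$, and repeat. The process stops because $Y(K)$ is finite.
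\end{proof}

\section{Bounds for shifted primes}
\label{s:primes}

In this section and the next, $q$ and $r$ denote rational primes. The Brun--Titchmarsh inequality \cite{MV} states that, for $U>m$,
\begin{equation}
\label{eq:bt}
\#\{q\leq U: q\equiv1\bmod m\}\leq\frac{2U}{\varphi(m)\log(U/m)}.
\end{equation}
By partial summation there is an absolute effective $c_0$ such that, for all $m\geq1$ and $U\geq16$,
\begin{equation}
\label{eq:btsum}
\sum_{q\leq U,\ q\equiv1\bmod m}\frac1q\leq c_0\frac{\log\log U}{\varphi(m)}.
\end{equation}
We also use Brun's upper bound sieve \cite[Thm.\ 2.2]{HR}, in the following form: for $2\leq A<B\leq U^{1/2}$,
\begin{equation}
\label{eq:brun}
\#\{q\leq U: q-1\text{ has no prime factor in }(A,B]\}\ll\frac{U}{\log U}\cdot\frac{\log A}{\log B}.
\end{equation}

\begin{lemma}
\label{le:density}
Let $\cQ$ be a set of primes of positive lower density. The positive integers $d$ for which some $q\in\cQ$ satisfies
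\begin{equation}
\label{eq:gcd}
\frac{q-1}{\gcd(q-1,d)}\leq q^{1/5}
\end{equation}
have density one.
\end{lemma}

\begin{proof}
Choose $\lambda>0$ such that the primes of $\cQ$ in $(T,T^2]$ have reciprocal sum at least $\lambda$ for all large $T$. Fix $0<\alpha<1/10$, and let $T$ be large in terms of $\alpha$. Write $q-1=k_qe_q$, where $k_q$ collects the prime factors up to $T^\alpha$.

Let $T\leq U\leq T^2$. Applying \eqref{eq:bt} to the prime powers $r^j\leq U^{1/2}$, and the trivial bound to the larger ones, gives
\[
\sum_{q\leq U}\log k_q\ll \frac{U}{\log U}\,\alpha\log T+U^{1/2}T^\alpha.
\]
So $k_q>T^{1/5}$ for only $O(\alpha U/\log U)$ primes $q\leq U$. By \eqref{eq:brun}, the same bound holds for the number with $k_q\leq T^{\alpha^2}$. The implied constants are absolute. Hence, if $\alpha$ is small enough in terms of $\lambda$, the set
\[
\cQ_T=\{q\in\cQ\cap(T,T^2] : T^{\alpha^2}<k_q\leq T^{1/5}\}
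\]
has reciprocal sum at least $\lambda/2$.

Let $B_T=\{e_q:q\in\cQ_T\}$. Each $e\in B_T$ has at most $2/\alpha$ prime factors, all in $(T^\alpha,T^2]$, so $\varphi(e)\geq e/2$. The primes $q\in\cQ_T$ with $e_q=e$ lie in $(eT^{\alpha^2},T^2]$ and are congruent to $1$ modulo $e$. By \eqref{eq:bt} their reciprocal sum is $O_\alpha(1/e)$. It follows that $\sum_{e\in B_T}1/e$ is bounded below by a positive constant independent of $T$.

The integers $d$ whose part supported on the primes in $(T^\alpha,T^2]$ equals a given $e\in B_T$ have density
\[
\frac1e\prod_{T^\alpha<r\leq T^2}\Bigl(1-\frac1r\Bigr)\geq\frac{\alpha}{3e}.
\]
These sets are disjoint for distinct $e$. So the multiples of elements of $B_T$ have density at least some $\gamma>0$ independent of $T$, and each of them satisfies \eqref{eq:gcd} for some $q\in\cQ_T$.

Finally, take $T_1,\dots,T_s$ such that the intervals $(T_i^\alpha,T_i^2]$ are disjoint. By the Chinese remainder theorem, the corresponding conditions on $d$ are independent. So the $d$ for which \eqref{eq:gcd} fails for every $q\in\cQ$ have upper density at most $(1-\gamma)^s$, for every $s$.
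\end{proof}

\section{Application to superelliptic curves}
\label{s:app}

Write $\mu(K)$ for the roots of unity in $K$, and $\mu_k$ for the $k$-th roots of unity. If $\cP$ is a Chebotarev set in $L$ of density at least $1/2$, let $\cQ(\cP)$ be the set of rational primes lying below a degree one prime of $\cP$. This set is decidable and has lower density at least $1/(2[L:\Q])$.

\subsection{Highly divisible exponents}

To get a constant that is uniform in $f$, we move every solution to one fixed CM curve, at the cost of a controlled field extension. Reductions of this kind appear in \cite{DG} and \cite{EH}.

\begin{proof}[Proof of Theorem~\ref{th:super}(a)]
Fix once and for all the data $K_1,X,\cA,S$ of Proposition~\ref{pr:kp} for the curve $U^4+V^4=1$ over $\Q$. Let $\tau=U^4\colon X\to\proj^1$. We may assume that $2\in S$ and that \eqref{eq:lift} holds for $\tau$ outside $S$. All implied constants below are effective and depend only on $n$ and $[K:\Q]$.

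Let $\theta_1,\dots,\theta_n$ be the roots of $f$, and put $t(x)=(x-\theta_1)/(\theta_2-\theta_1)$. Define
\[
Z=\tau^{-1}\bigl(\{\infty\}\cup\{t(\alpha):f(\alpha)\in\{0,1\}\}\bigr).
\]
This set has $O(1)$ points, each of degree $O(1)$ and height $O(\log H)$. Let $F_0$ be generated by $K$, $K_1$, the roots of $f(f-1)$, and the points of $Z$. It has degree $O(1)$ and discriminant $H^{O(1)}$. Add to $S$ the primes ramified in $F_0$, and those dividing the norms of the leading coefficient and the discriminant of $f$. Then $\prod_{p\in S}p\leq H^{O(1)}$.

Suppose $f(x)=y^d\neq0$ with $x,y\in K$. For $C$ large, $4n$ divides $d$. Let $v$ be a normalized valuation of $F_0$ not above $S$. If $v(x)\geq0$, then at most one $v(x-\theta_i)$ is nonzero, and it is divisible by $d$. If $v(x)<0$, then every $v(x-\theta_i)$ equals $v(x)$, and $d$ divides $nv(x)$. In both cases $4$ divides $v(t(x))$ and $v(1-t(x))$. So the fourth roots of $t(x)$ and $1-t(x)$ generate an extension unramified outside $S$. Lifting through the \'etale cover, we get an extension $F/F_0$ of degree $O(1)$, unramified outside $S$, and a point $\xi\in X(F)$ with $\tau(\xi)=t(x)$.

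Let $\qri$ be a prime of $F$, not above $S$, of norm at most $H^C$. Since $N\qri-1$ divides $d$, the value $f(x)$ reduces to $0$, $1$ or $\infty$. So $x$ meets either $\infty$ or a root of $f(f-1)$, and by \eqref{eq:lift} the point $\xi$ meets $Z$ at $\qri$. By \eqref{eq:trace}, the class function
\[
\psi=\prod_{z\in Z}(\chi_\xi-\chi_z)
\]
vanishes at $\Frob_\qri$. It is a linear combination of matrix entries of $\bigotimes_{z\in Z}(\rho_\xi\oplus\rho_z)$, which has dimension $O(1)$. For $C$ large, Lemma~\ref{le:faltings} gives $\psi=0$. By Lemma~\ref{le:conn}, applied to the image of $\rho_\xi\oplus\bigoplus_z\rho_z$, one factor of $\psi$ vanishes identically.

Lemma~\ref{le:isog} now gives $h(\xi)=O(\log H)$, and so $d\,h(y)=h(f(x))=O(\log H)$. But $d\geq H^C-1$, and a nonzero element of $K$ that is not a root of unity has height bounded below effectively in terms of $[K:\Q]$. For $C$ large, $y$ is therefore a root of unity. Its order is $O(1)$ and so divides $d$. Thus $f(x)=1$.
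\end{proof}

\subsection{Counting the exceptional exponents}

For $a\in K^\times$, let $I(a)$ be the set of primes $r$ such that $a\notin\mu(K)K^{\times r}$.

\begin{lemma}
\label{le:powers}
Let $Y/K$ be a curve of genus at least $2$, and let $u\in K(Y)$ be nonconstant. Given $R>0$, one can compute $U$ such that
\[
\sum_{r\in I(u(P)),\ r\leq U}\frac1r\geq R
\]
for every $P\in Y(K)$ with $u(P)\notin\mu(K)\cup\{0,\infty\}$.
\end{lemma}

\begin{proof}
Take $L$ from Theorem~\ref{th:main}, and put $\lambda=1/(2[L:\Q])$ and $\eta=\lambda/(8c_0)$. Let $w$ be an integer with $w\geq1/\eta$. We will compute $w'>w$ such that, for every such $P$, the primes of $I(u(P))$ in $(w,w']$ have reciprocal sum at least $\eta$. Since $\eta$ does not depend on $w$, the lemma follows by iteration.

Choose $b$ with $\sum_{r\leq w}1/\varphi(r^{b+1})\leq\eta$. Put
\[
k=\#\mu(K)\prod_{r\leq w}r^b,\qquad Z=u^{-1}(\mu_k\cup\{0,\infty\}).
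\]
Take $\cP$ from Theorem~\ref{th:main} for this $Z$ and $\delta=1/2$, and remove the finitely many primes excluded in \eqref{eq:lift} for $u$. By search, find $w'>\max(w,16)$ such that the primes of $\cQ(\cP)$ up to $w'$ have reciprocal sum greater than $\frac\lambda2\log\log w'$.

Let $a=u(P)$, and suppose the primes of $I(a)\cap(w,w']$ have reciprocal sum less than $\eta$. Consider the primes $q\leq w'$ for which $q-1$ is divisible by one of the following:
\[
r\ \text{ with } r\in I(a)\cap(w,w'];\qquad r^2\ \text{ with } r>w;\qquad r^{b+1}\ \text{ with } r\leq w.
\]
By \eqref{eq:btsum}, their reciprocal sum is at most $c_0(2\eta+\eta+\eta)\log\log w'=\frac\lambda2\log\log w'$. So some $q\in\cQ(\cP)$ with $q\leq w'$ is not among them.

For this $q$, the integer $q-1$ divides $km$, where $m$ is a product of distinct primes outside $I(a)$. Hence $a\in\mu(K)K^{\times m}$, and $a^k$ is a $(q-1)$-th power in $K$. At a degree one prime $\pri\in\cP$ above $q$, the value $a$ therefore meets $\mu_k\cup\{0,\infty\}$. So $P$ meets $Z$ at $\pri$, although $P\notin Z$. This contradicts Theorem~\ref{th:main}(ii).
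\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:super}(b)]
Choose a finite set $\Lambda$ of primes $\ell\geq5$ with $\prod_{\ell\in\Lambda}(1-1/\ell)<\varepsilon/3$. The curves $Y_\ell\colon y^\ell=f(x)$ have genus at least $2$. The number of rational points on such a curve is bounded explicitly in terms of its genus, its primes of bad reduction, and $K$ \cite[Thm.\ 1.6]{YYZ}. So we can compute $B\geq\sum_{\ell\in\Lambda}\#Y_\ell(K)$. Choose $R$ with $Be^{-R}<\varepsilon/3$, and let $U$ satisfy Lemma~\ref{le:powers} for the function $u=f(x)$ on each $Y_\ell$.

Suppose $d$ is divisible by some $\ell\in\Lambda$ and admits a nontrivial solution $(x,y)$. Then $a=f(x)$ is the value of $u$ at a point of $Y_\ell(K)$, so it is one of at most $B$ numbers. It is neither zero nor a root of unity. As $a$ is a $d$-th power, $d$ has no prime factor in $I(a)$. By inclusion--exclusion, the number of $d\leq T$ admitting a nontrivial solution is at most
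\[
\frac{\varepsilon T}{3}+2^{\#\Lambda}+B\bigl(e^{-R}T+2^U\bigr).
\]
This is at most $\varepsilon T$ once $T$ exceeds a computable bound.
\end{proof}

\subsection{Two simultaneous powers}

The remaining statements are special cases of the following.

\begin{theorem}
\label{th:two}
Let $u,v\in K(x)^\times$ be multiplicatively independent modulo constants. There is a decidable set $\cD$ of density one with the following property. If $d\in\cD$, $x\in K$, and $u(x),v(x)\in K^{\times d}$, then $u(x)$ and $v(x)$ are roots of unity.
\end{theorem}

\begin{proof}
Let $G\in\cO_K[U,V]$ be an irreducible equation for the image of $(u,v)$. This curve is not a coset of a subtorus. By the theorem of Ihara, Serre and Tate, it has only finitely many points $(\zeta,\zeta')$ whose coordinates are roots of unity, and these points are computable \cite{BS}. Let $Z_0\subset\proj^1(\Qbar)$ consist of the zeros and poles of $u$ and $v$, together with the fibers $u^{-1}(\zeta)$ for these points.

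Call $q$ \emph{bad} if it divides the norm to $\Q$ of a nonzero number $G(\zeta,\zeta')$, where $\zeta,\zeta'\in\mu_k$ for some $k\leq q^{1/5}$. Such a norm has size $\exp(O(k))$, and so has $O(k)$ prime factors. The number of bad primes up to $T$ is therefore
\[
O\Bigl(\sum_{k\leq T^{1/5}}k^3\Bigr)=O(T^{4/5}).
\]

For all primes $\ell$ beyond a computable bound $\ell_0\geq5$, the field $K(x,u^{1/\ell},v^{1/\ell})$ is the function field of a curve $Y_\ell$ which is geometrically a $(\Z/\ell)^2$-cover of $\proj^1$, branched over at least three points. It has genus at least $2$. Apply Theorem~\ref{th:main} to $Y_\ell$, the preimage $Z$ of $Z_0$, and $\delta=1/2$. From the resulting set $\cP_\ell$, remove the primes excluded in \eqref{eq:lift} for $u$, for $v$, and for $Y_\ell\to\proj^1$. Let $\cQ_\ell$ be the set of primes in $\cQ(\cP_\ell)$ that are not bad. It is decidable and has positive lower density.

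Let $\cD_0$ be the set of $d$ having a prime factor $\ell>\ell_0$ such that \eqref{eq:gcd} holds for some $q\in\cQ_\ell$. Since \eqref{eq:gcd} bounds $q$ in terms of $d$, the set $\cD_0$ is decidable. By Lemma~\ref{le:density}, it contains almost all multiples of each prime $\ell>\ell_0$. As $\sum1/\ell$ diverges, $\cD_0$ has density one.

Let $d\in\cD_0$, with $\ell$ and $q$ as above, and suppose $u(x),v(x)\in K^{\times d}$. Then $x$ lifts to a point $P\in Y_\ell(K)$. Let $\pri\in\cP_\ell$ be a degree one prime above $q$, and let $w$ be a place above $\pri$. We claim that $x$ meets $Z_0$ at $w$. This is clear if $u(x)$ or $v(x)$ is not a unit at $w$. Otherwise both reduce to $d$-th powers in $\F_q^\times$. They are then congruent to some $\zeta,\zeta'\in\mu_k$, where $k=(q-1)/\gcd(q-1,d)\leq q^{1/5}$. So $G(\zeta,\zeta')\equiv0$ modulo $w$. Since $q$ is not bad, $G(\zeta,\zeta')=0$, and the claim follows from \eqref{eq:lift}.

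Thus $P$ meets $Z$ at $\pri$. Theorem~\ref{th:main}(ii) gives $P\in Z$, so $x\in Z_0$. Finally, for only a computable finite set of $d$ can a $K$-rational point of $Z_0$ make $u$ or $v$ a nonzero $d$-th power that is not a root of unity. Removing these $d$ from $\cD_0$ gives $\cD$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:fermat}]
Apply Theorem~\ref{th:two} to $u(t)=t$ and $v(t)=(c-at)/b$, evaluated at $t=x^d$. For $d\in\cD$ we can then list the $K$-points of the projective Fermat curve. The points of $Y(\Q)$ lie in the fibers above them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:super}(c)]
Write $f=f_1f_2$ with $f_1,f_2\in\Z[x]$ nonconstant, and let $n_1=\deg f_1$. The factors are coprime because $f$ is separable. Suppose $f(x)\in\Q^{\times d}$, and let $p$ be a prime.

If $v_p(x)$ is sufficiently negative, then $nv_p(f_1(x))-n_1v_p(f(x))$ is a constant determined by the leading coefficients. Otherwise $v_p(f_1(x))$ and $v_p(f_2(x))$ are bounded below, the smaller is bounded above by coprimality, and their sum is divisible by $d$. In either case $nv_p(f_1(x))$ is congruent modulo $d$ to an integer in a computable finite range independent of $x$ and $d$. This range is $\{0\}$ unless $p$ divides the leading coefficient of $f$ or the resultant of $f_1$ and $f_2$.

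Hence there is a computable finite set $\mathcal{C}\subset\Q^\times$, independent of $x$ and $d$, such that $f_1(x)^n/c\in\Q^{\times d}$ for some $c\in\mathcal{C}$. For each $c\in\mathcal{C}$, the functions $u=f_1^n/c$ and $v=f$ are multiplicatively independent modulo constants. Intersect the finitely many sets given by Theorem~\ref{th:two}. For $d$ in the intersection, every solution has $f(x)\in\{0,\pm1\}$, and so is trivial.
\end{proof}

\end{document}
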